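\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\diam}{\operatorname{diam}}

\title{\bf Large maps with matter in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random maps of genus $g$ coupled to an arbitrary finite spin system
with local interactions of finite energy. The maps follow a subcritical
Boltzmann law, so their size is of order $g$. We prove that typical distances,
the diameter and the local injectivity radius are all of order $\log g$, and
that every subsequential local limit is a hyperbolic map of the plane. This
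covers the Ising and Potts models at all positive temperatures and in any
field, as well as models with no known exact solution. The main ingredient is
an inequality between the partition functions of different genera, with a
power saving in the error term. We prove it by cutting a map along a tree and
regluing its faces at random.
\end{abstract}

\section{Introduction}

A \textbf{map} is a connected closed oriented surface obtained by gluing
finitely many polygons along their sides. It is \textbf{rooted} if one side,
or equivalently one oriented edge, is distinguished. Ray \cite{Ray} proved
that a uniform one-face map whose genus is proportional to its size has
logarithmic distances, diameter and injectivity radius. He also recorded the
expectation that hyperbolic behaviour in high genus does not depend on the
class of maps considered. We prove that his three conclusions hold for a
general class of maps decorated by statistical mechanics models.

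Fix a finite graph $X$. Its vertices are called \textbf{colours} and its
oriented edges \textbf{letters}. The reverse of a letter $a$ is written
$\bar a$, and a loop is allowed to be its own reverse. A \textbf{word} is a
closed walk of positive length in $X$. A \textbf{tile} is an oriented polygon
whose sides spell a word, so that its corners are coloured. A \textbf{model}
is a finite nonempty list of tiles, together with a positive weight for each
tile and for each colour.

A \textbf{patch} $A$ is a compact oriented surface made of copies of the tiles
by gluing some pairs of sides carrying reverse letters. The other sides are
\textbf{free}. They form the boundary circles of $A$, called \textbf{holes},
and each hole spells a word. We write $|A|$ for the number of tiles, and
$w(A)$ for the product of the weights of the tiles and of the colours of the
interior vertices. Let $\M_g$ be the set of rooted maps of genus $g$ made of
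tiles, and put
\[
F_g=\sum_{M\in\M_g}w(M).
\]
Throughout the paper we assume the following two conditions.
\begin{itemize}
\item[(F)] \emph{Finite energy.} There is a constant $C$ such that any
nonempty list of words of total length $\ell$ is spelled by the holes of some
connected patch of genus $0$ with at most $C\ell$ tiles.
\item[(S)] \emph{Subcriticality.}
$\sum_{M\in\M_0}w(M)e^{\eta_0|M|}<\infty$ for some $\eta_0>0$.
\end{itemize}
Both conditions concern genus $0$ only. We shall see that they imply
$0<F_g<\infty$. Let $M_g$ be the random element of $\M_g$ with law
$w(M)/F_g$. With high probability $|M_g|$ is of order $g$, so this is a high
genus regime. If all tile weights are multiplied by $t$, there is a $t_c>0$
such that (S) holds for $t<t_c$, while $F_g=\infty$ for $t>t_c$. Thus (S)
excludes at most one value of $t$ for which $M_g$ makes sense.

Here are some examples. Let $X$ be a complete graph with a self-reverse loop
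at each colour, and take all triangles as tiles. A sphere with holes of total
length $\ell$ can be triangulated with $O(\ell)$ triangles and its inner
vertices coloured arbitrarily, so (F) holds. We obtain triangulations coupled
to any finite spin system with finite interactions on edges and faces, in any
external field. The Ising and Potts models, ferromagnetic or not, are of this
kind. Multiple edges in $X$ give spins on edges, and hence the maps of
multi-matrix models with positive cubic couplings. Adding further tiles of any
degree preserves (F). Some hard constraints are also allowed, such as the
hard-core model on triangulations, or bipartite $2p$-angulations with $p\ge2$.

Our first main result concerns the graph distance $d$.

\begin{thm}\label{thm:dist}
Let $V_1,V_2$ be independent uniform vertices of $M_g$.
\begin{itemize}
\item[(i)] There is $\ve>0$ such that $\P(d(V_1,V_2)>\ve\log g)\to1$ as
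$g\to\infty$.
\item[(ii)] For every $q>0$ there is $C$ such that
$\P(\diam(M_g)>C\log g)=O(g^{-q})$. The same bound holds for the dual graph.
\end{itemize}
\end{thm}

As in \cite{Ray}, the \textbf{local injectivity radius} $I_g$ is the largest
$r$ such that the vertices within distance $r$ of the root vertex span no
non-contractible circuit.

\begin{thm}\label{thm:inj}
There is $\ve>0$ such that $\P(I_g>\ve\log g)\to1$.
\end{thm}

A set $S$ of tiles is \textbf{connected} if it is connected in the dual graph,
and $\partial S$ denotes the set of dual edges leaving $S$.

\begin{thm}\label{thm:hyp}
There is $c>0$ such that the following hold.
\begin{itemize}
\item[(i)] The sequence $(M_g)$ is tight in the local topology. Every
subsequential limit is almost surely homeomorphic to the plane, and has
anchored expansion: only finitely many finite connected sets $S$ containing
the root tile satisfy $|\partial S|\le c|S|$.
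\item[(ii)] With high probability, every set $S$ of tiles with
$g^{1-c}\le|S|\le|M_g|/2$ satisfies
$|\partial S|\ge c|S|/\log(|M_g|/|S|)$, and satisfies $|\partial S|\ge c|S|$
if it is connected.
\end{itemize}
\end{thm}

Let us compare these statements with earlier work. The proofs for one-face maps
\cite{Ray,ACCR} rest on the bijection of \cite{CFF}. Budzinski and Louf found
the local limits of uniform triangulations \cite{BL1} and of bipartite maps
with prescribed degrees \cite{BL2}, and Louf \cite{Louf} obtained a
logarithmic planarity radius for uniform quadrangulations. The closest result
is that of Budzinski, Chapuy and Louf \cite{BCL}, who proved an isoperimetric
inequality and a logarithmic diameter for uniform triangulations. For that
model Lions \cite{Li2} has since found the constant in the typical distance.
The proof in \cite{BCL} needs the Goulden--Jackson recursion \cite{GJ}, which
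comes from the KP hierarchy, and an explicit formula for the growth rate of the
number of triangulations. Lions \cite{Li1} gave a proof of local planarity
without the recursion, and pointed out that it should apply to decorated
models. We know of no earlier logarithmic bound on the diameter for general
face weights or for spin systems, even for the Ising model.

In place of exact formulas we use the following inequality. Put
\[
\phi(g)=\frac1g\log\frac{F_g}{(2g)!}.
\]

\begin{thm}\label{thm:mono}
There are $C$ and $\kappa\in(0,1)$ such that
$\phi(h)\ge\phi(g)-Cg^{-\kappa}$ for all $h\ge g\ge1$.
\end{thm}

Since $\phi$ is bounded, it follows that $\phi$ converges. Our bound on the
diameter needs more than this, and uses the power $g^{-\kappa}$ in an essential
way.

Unlike in \cite{Ray,BCL}, the size of our maps is random. By Markov's
inequality, the statements that hold with high probability remain true given
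$|M_g|=n$, for all $n$ outside a set of sizes of probability $o(1)$. We do not
prove them for every prescribed size. We also do not claim that the local limit
is unique.

Constants $c,C>0$ may change from line to line. They depend only on the model,
unless a subscript or the context indicates otherwise. The genus $g$ is assumed
large where needed. We write $D$ for the largest degree of a tile, so a patch
with $m$ tiles has at most $Dm$ sides and genus at most $Dm$.

\paragraph{Overview of the paper:} Section \ref{sec:prel} collects the basic
estimates, one of which is proved in Appendix \ref{app}. Section
\ref{sec:outline} describes the strategy. Section \ref{sec:lower} treats the
lower bound, the injectivity radius and local limits. Theorem \ref{thm:mono} is
proved in Section \ref{sec:mono}, and the upper bound in Section
\ref{sec:upper}.

\section{Preliminaries}\label{sec:prel}

\subsection{Surgery}

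For each list of words we fix a rooted patch as in (F), and call it the
\textbf{connector} of the list. To \textbf{cap} a patch is to glue onto each
hole the connector of the reversed word, which is a disc. Gluing or ungluing
one pair of sides changes the weight by a bounded factor.

A \textbf{subpatch} $A$ of a closed surface consists of some of its tiles and
some of the gluings between them. If the holes of a patch $Q$ spell the same
words as those of $A$, we may \textbf{replace} $A$ by $Q$. Each free side of
$Q$ inherits the gluing of the corresponding side of $A$. Cells that are not
interior to $A$ are unaffected, so the Euler characteristic changes by
$\chi(Q)-\chi(A)$. In particular, replacing a connected subpatch of genus $k$
by its connector keeps a map connected and lowers its genus by $k$.

Let $F_g(m)$ be the total weight of the maps in $\M_g$ with at least $m$ tiles.

\begin{lem}\label{lem:surg}
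\begin{itemize}
\item[(i)] $\sum_{k_1+\dots+k_p=k}\prod_iF_{k_i}(m_i)\le
C^pF_k(m_1+\dots+m_p-p)$.
\item[(ii)] $gF_{g-1}\le CF_g$ for large $g$.
\item[(iii)] Let $A$ be a rooted connected patch of genus $k$ with $\ell\ge1$
free sides. The maps of $\M_g$ that contain $A$ at the root have total weight
at most $C^\ell w(A)F_{g-k}$.
\item[(iv)] For every $\ve>0$, the rooted connected patches of genus $k$ with
$m$ tiles and $\ell\ge1$ free sides have total weight at most
$C_\ve^\ell e^{\ve m}F_k(m)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Take the disjoint union of $p$ rooted maps. Replace their root tiles, seen
as $p$ discs, by one connector, and root the result at the root of the
connector. We call this the \textbf{connected sum}. Genera add. Given the words
of the $p$ root tiles, the operation is injective.

(ii) In a map of genus $g-1$, replace the root tile and one other tile by a
connector. This adds a handle and is boundedly many-to-one. There are at least
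$cg$ choices for the second tile.

(iii) Replace $A$ by its connector. For fixed $A$ this is injective.

(iv) Cap the patch. It is recovered from the resulting map by choosing $\ell$
sides among at most $D(m+C\ell)$. Now use
$\binom n\ell\le e^{xn}x^{-\ell}$ with $x=\ve/D$.
\end{proof}

\subsection{First estimates on partition functions}

The number of rooted undecorated maps of genus $k$ with $\ell$ edges is at most
\begin{equation}\label{eq:count}
C^\ell(2k)!.
\end{equation}
Indeed, deleting the edges dual to a spanning tree of the dual leaves a
one-face map, and the deleted edges are non-crossing chords of its face. The
one-face map is a plane tree with $4k$ extra half-edges, which can be paired in
at most $(4k-1)!!\le4^k(2k)!$ ways. All other choices number at most $C^\ell$.

The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{prop:crude}
There is $\eta>0$ such that, for all $g,m\ge0$,
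\[
F_g\ge c^{g+1}(2g)!\qquad\text{and}\qquad F_g(m)\le C^{g+1}(2g)!\,e^{-\eta m}.
\]
Moreover, $\M_g$ contains a map with $O(g+1)$ tiles.
\end{prop}

Hence $\phi$ is bounded, Lemma \ref{lem:surg}(ii) holds for all $g\ge1$, and
\begin{equation}\label{eq:tail}
F_k(m)\le C^{k+1}e^{-\eta m}F_k,\qquad
F_{g-k}\le(C/g)^kF_g\quad\text{if }k\le g/2.
\end{equation}
The first bound holds for every $k$. It gives $\E|M_k|^j\le C_j(k+1)^j$, and a
constant $C_0$ such that $\P(|M_g|>C_0g)\le e^{-g}$.

Given the unrooted map, the root is a uniform side. So on the event
$|M_g|\le C_0g$, the expected number of sides with a given property is at most
$DC_0g$ times the probability that the root has it. We refer to this as
\textbf{rerooting}.

\subsection{The neighbourhood of the root}

\begin{lem}\label{lem:small}
There is $\delta>0$ such that, for $m\le2g^{1/3}$, the root tile of $M_g$ lies
in a connected set $S$ with $|S|=m$ and $|\partial S|\le\delta m$ with
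probability at most $Ce^{-cm}$.
\end{lem}

\begin{proof}
Such a set is not the whole map. By Lemma \ref{lem:surg}(iii) and (iv) with
$\ve=\eta/2$, Proposition \ref{prop:crude} and \eqref{eq:tail}, the probability
is at most
\[
\sum_{1\le\ell\le\delta m}\ \sum_{k\le Dm}C^\ell e^{-\eta m/2}(2k)!\,(C/g)^k.
\]
Since $k^2=o(g)$, we have $(2k)!(C/g)^k\le2^{-k}$. Take $\delta$ small.
\end{proof}

A \textbf{pattern} $\Gamma$ is a rooted map with letters on its oriented edges
and with arbitrary faces. A \textbf{copy} of $\Gamma$ is a subgraph of $M_g$
containing the root edge which, with the inherited cyclic orders and letters, is
isomorphic to $\Gamma$. For a vertex $v$, let $\Pi_L(v)$ be the largest product
of the vertex degrees along a simple path of length at most $L$ from $v$.

\begin{lem}\label{lem:sub}
Let $1\le L\le\log g$ and let $v^*$ be the root vertex. Both $\Pi_L(v^*)$ and
the number of sides starting within distance $L$ of $v^*$ have expectation at
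most $C^L$.
\end{lem}

\begin{proof}
Let $\Gamma$ have $r$ edges and genus $k$. Cut the map along a copy of
$\Gamma$, and glue a single connector onto all the holes. This gives a map of
genus $g-k$, from which the original map and the copy are recovered. So the
expected number of copies is at most $C^rF_{g-k}/F_g$. By \eqref{eq:count} and
\eqref{eq:tail}, for $r\le g^{1/3}$ the expected number of connected subgraphs
with $r$ edges containing the root edge is at most $C^r$.

A side starting within distance $L$ of $v^*$ lies in such a subgraph with
$r\le L+2$. For $\Pi_L$, take an optimal path and choose a side starting at each
of its vertices. The path, the chosen edges and the root edge form a subgraph
with $r\le2L+2$, and each subgraph arises from at most $4^r$ choices.
\end{proof}

\section{Proof outline}\label{sec:outline}

As in Mirzakhani's work on hyperbolic surfaces \cite{Mir} and in \cite{BCL}, we
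bound the expected number of bottlenecks. A bottleneck that separates genus $k$
from genus $g-k$ has weight about $F_kF_{g-k}/F_g$. If $F_g$ were exactly
$(2g)!$ times an exponential, this would be $\binom{2g}{2k}^{-1}$. The
uncertainty in Proposition \ref{prop:crude} is large enough to destroy this
gain. Theorem \ref{thm:mono} restores it for $k\gg g^{1-\kappa}$.

To prove Theorem \ref{thm:mono}, we cut a typical map along a spanning tree made
mostly of short geodesics. The tiles become the vertices of a one-face map, as
in the distance encoding of Chapuy, Marcus and Schaeffer \cite{CMS}. We label
each tile by the letters read along the geodesics from its corners. There are
only $\sqrt g$ labels, and any regluing that respects them closes up again
except along a short boundary. We may therefore multiply the number of tiles of
each label by $h/g$ and reglue at random. Counting by labels in this way is
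borrowed from the coloured configuration model of Bordenave and Caputo
\cite{BC}.

We have no isoperimetric inequality for sets with between $g^{1/3}$ and
$g^{1-\kappa}$ tiles. However, a set with a short boundary looks like a
Boltzmann map of its own genus, so it cannot itself be split into two large
parts by a short cut. Applying this at every scale bounds the total time that a
growing ball loses at bottlenecks.

\section{Lower Bound and Injectivity radius}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:dist} part (i)]
Suppose $M_g$ has $N_V$ vertices and $N_E\ge2g$ edges. By Cauchy--Schwarz, the
mean root degree given the unrooted map is at least $2N_E/N_V$. Lemma
\ref{lem:sub} gives $\E[g/N_V]\le C$, so $N_V\ge g^{0.9}$ with high
probability. By the same lemma and rerooting, the expected number of pairs of
vertices within distance $L$, on the event $|M_g|\le C_0g$, is at most $gC^L$.
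Thus $\P(d(V_1,V_2)\le L)\le o(1)+C^Lg^{-0.8}$.
\end{proof}

We need the following estimate. Its proof is postponed to Section
\ref{sec:rem}, and nothing in Sections \ref{sec:mono} and \ref{sec:upper}
depends on the present section.

\begin{lem}\label{lem:neck}
$gF_{g-1}+\sum_{0<k<g}F_kF_{g-k}\le Cg^{-1/4}F_g$.
\end{lem}

A copy of $\Gamma$ is \textbf{flat} if $\Gamma$ has genus $0$ and cutting along
the copy leaves one piece for each face of $\Gamma$, all but one of them discs.
A flat copy lies in a disc of the surface.

\begin{lem}\label{lem:flat}
Let $\Gamma$ have $r$ edges and at most $s$ faces. The expected number of copies
of $\Gamma$ that are not flat is at most $C_s^rg^{-1/4}$. The expected number of
flat copies in which some disc has at least $m$ tiles is at most
$C_s^re^{-\eta m}$.
\end{lem}

\begin{proof}
Constants may depend on $s$. Let $\gamma$ be the genus of $\Gamma$. Cut along a
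copy, and let the $i$th piece have genus $k_i$ and $s_i$ holes. With
$k_i'=k_i+s_i-1$, Euler's formula gives $g=\gamma+\sum k_i'$. There are
boundedly many ways to distribute the holes among the pieces. Capping the
$i$th piece and marking its caps shows that its possible values have total
weight at most
\[
C^r(k_i+1)^{s_i-1}F_{k_i}.
\]
By Lemma \ref{lem:surg}(ii) this is at most $C^rF_{k_i'}$, and at most
$C^rgF_{g-1}$ if $k_i'=g$ and $s_i\ge2$.

We sum over the genera using Lemma \ref{lem:surg}(i). If $\gamma>0$, the sum is
at most $C^rF_{g-\gamma}\le C^rF_{g-1}$. If $\gamma=0$, the terms with some
$0<k_i'<g$ contribute at most $C^r\sum_{0<k<g}F_kF_{g-k}$. In the other terms
some $k_i'$ equals $g$ and the remaining pieces are discs, so the copy is flat
unless $s_i\ge2$. The first claim now follows from Lemma \ref{lem:neck}. For
the second, the total weight is at most $C^rF_0(m)F_g$.
\end{proof}

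\begin{proof}[Proof of Theorem \ref{thm:inj}]
If the ball of radius $L$ contains a non-contractible circuit, then some
fundamental circuit of a breadth-first spanning tree of the ball is
non-contractible. So there is a non-flat copy of a pattern with at most $2L+2$
edges and at most two independent circuits, the second possibly coming from the
root edge. There are at most $C^L$ such patterns, and each has at most three
faces. The probability is therefore at most $C^Lg^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp} part (i)]
Tightness follows from Lemma \ref{lem:sub}. Fix a radius, and apply Lemma
\ref{lem:flat} to each possible shape of the ball. With high probability the
ball is flat, and the sizes of its discs are tight. Hence in a subsequential
limit every ball lies in a disc. The limit is a simply connected non-compact
surface, that is, a plane. The bound of Lemma \ref{lem:small} passes to the
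limit for every $m$, and the Borel--Cantelli lemma gives anchored expansion.
\end{proof}

\section{Comparing genera}\label{sec:mono}

In this section we prove Theorem \ref{thm:mono}.

\subsection{A short tree}

\begin{lem}\label{lem:tree}
There is a constant $C_2$ such that for every small $\alpha>0$ there is
$\beta\in(0,1/8]$ with the following property. Put
$L=\lfloor\alpha\log g\rfloor$. With probability at least $1/2$ we have
$|M_g|\le C_0g$, and $M_g$ has a subtree $T_0$ with at most $g^{1-\beta}$ edges
such that every vertex $v\notin T_0$ satisfies $d(v,T_0)\le L$ and
$\Pi_L(v)\le C_2^L$.
\end{lem}

\begin{proof}
Call $v$ heavy if $\Pi_L(v)>C_2^L$. For $C_2$ large, Lemma \ref{lem:sub} shows
that the root vertex is heavy with probability at most $e^{-L}$.

Put $r=\lfloor L/(3D)\rfloor$ and $\rho=(1+\delta/D)^{1/3}$, so that
$\rho^r\le g^{1/3}$. Call a tile poor if its ball $B_r$ in the dual graph has
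fewer than $\rho^r$ tiles. Since $|B_{j+1}|\ge|B_j|+|\partial B_j|/D$, a poor
tile has a ball with $r/2\le|B_j|\le g^{1/3}$ and
$|\partial B_j|\le\delta|B_j|$. By Lemma \ref{lem:small} and rerooting, with
probability at least $1/2$ we have $|M_g|\le C_0g$ and there are at most
$Cge^{-cL}$ poor tiles and heavy vertices.

Let $S$ initially consist of the root tile. While some tile is at dual distance
$2r+1$ from $S$, select it and add it to $S$, together with a geodesic to $S$.
The selected tiles have disjoint balls of radius $r$, so there are at most
$C_0g\rho^{-r}+Cge^{-cL}$ of them. At the end, every vertex is within distance
$2rD\le L$ of a vertex of $S$. Take the edges of the tiles of $S$, add a
geodesic to them from each heavy vertex, and let $T_0$ be a spanning tree of
this graph. It has at most $CLge^{-cL}$ edges.
\end{proof}

From now on we write $\Delta=g^{1-\beta}\log g$.

\subsection{Types}

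Let $M$ be a map as in Lemma \ref{lem:tree}, and fix $T_0$. The
\textbf{height} of a vertex is its distance to $T_0$. We give $M$ a random
\textbf{marking} by making the following uniform choices.
\begin{enumerate}
\item Choose a first side in every tile.
\item For every vertex $v\notin T_0$, choose a \textbf{parent edge} among the
$d^-(v)$ edges joining $v$ to a lower vertex. These edges and $T_0$ form a
spanning tree. The duals of the remaining edges are called \textbf{links}. They
form a connected graph on the tiles, with $|M|+2g-1$ edges by Euler's formula.
\item Repeatedly remove the leaves of the graph of links. The removed links are
\textbf{pendant}, and we orient them towards what remains. The other links are
\textbf{core}. Choose an orientation for each core link.
\end{enumerate}
Every tile then has the following property.
\begin{itemize}
\item[$(*)$] Either it has one outgoing pendant link and no core link, or it has
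no outgoing pendant link and at least two ends of core links.
\end{itemize}
A link leaves a tile through a side marked $+$ and enters through a side marked
$-$. The two sides of a parent edge are marked \textbf{up} and \textbf{down},
according to the change of height along them. The sides of the edges of $T_0$
are marked \textbf{idle}.

Next we give each corner an \textbf{address}. At a vertex of $T_0$, the address
is the colour. At a vertex $v\notin T_0$, it is a triple $(x,a,i)$. Here $a$ is
the letter on the up side of the parent edge of $v$, and $x$ is the address of
the corner where that side starts. The \textbf{counter} $i$ is found by turning
around $v$ from the up side of the parent edge to its down side. It starts at
$1$ and increases by $1$ whenever we cross an edge to a lower vertex, so it ends
at $d^-(v)$. The two corners at the lower end of a parent edge have the same
address, and an address determines the height.

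The \textbf{class} of a link records whether it is core or pendant, the letter
on its $+$ side, and the addresses of the four adjacent corners. The
\textbf{type} of a tile records the tile with its first side, the marks of its
sides, the addresses of its corners and the classes of its links.

The counters in an address have product at most $C_2^L$. The number of
sequences of $j$ positive integers with product at most $P$ is at most
$P^2\zeta(2)^j$. So there are at most $C^L$ addresses, classes and types, with
$C$ independent of $\alpha$. We fix $\alpha$ so that these numbers are at most
$\sqrt g$.

For a type $\tau$, let $w_\tau$ be the weight of the tile times the weights of
the colours at the starting corners of its down sides. Let $\pi_\tau$ be the
product of the inverse of its degree, a factor $1/2$ for each core side marked
$+$, and the inverses of the counters at the starting corners of its down
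sides. Then, with products over the tiles of $M$,
\begin{equation}\label{eq:prod}
\P(\text{marking})=\prod\pi_\tau,\qquad w(M)\le e^{O(\Delta)}\prod w_\tau.
\end{equation}
The factors $\pi_\tau$ will prevent us from counting a map once for each of its
exponentially many markings.

\paragraph{Zipping.} Take any collection of typed tiles, and glue some $+$ sides
to $-$ sides of the same class. Whenever an up side is immediately followed
along a hole by a down side, glue these two sides, and continue as long as
possible. We call this \textbf{zipping}.

To see that it is allowed, consider the corners between the two sides.
Consecutive ones are separated by an edge dual to a link, or by the lower end
of an edge already zipped. By induction, crossing such an edge preserves the
entries $x,a$ of the address, and increases the counter exactly when the edge
leads to a lower vertex. So the two sides carry reverse letters, and their
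lower corners have the same address, which continues the induction.

Each step creates an interior vertex $v$ at the top of the new edge. We call it
\textbf{regular}. Its last counter equals the number $d^-(v)$ of its edges to
lower vertices. Zipping changes neither the components nor their genera.

\paragraph{A dominant profile.} The \textbf{profile} of a marked map is the list
of the numbers $N_\tau$ of tiles of each type. It determines the number $E_\xi$
of links of each class $\xi$. Put
\[
\Phi=\log\Bigl(\prod_\xi E_\xi!\ \prod_\tau
\frac{(w_\tau\pi_\tau)^{N_\tau}}{N_\tau!}\Bigr).
\]
A rooted marked map has $\prod N_\tau!$ distinct numberings of its tiles within
types. The numbered map is determined by the links, the pairing of the idle
sides and the root, because zipping restores the parent edges. There are
$\prod E_\xi!$ choices for the links and $e^{O(\Delta)}$ for the rest. There are
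at most $(C_0g+1)^{\sqrt g}$ profiles. By Lemma \ref{lem:tree} and
\eqref{eq:prod}, some profile satisfies
\begin{equation}\label{eq:profile}
\Phi\ge\log F_g-O(\Delta),\qquad\sum E_\xi-\sum N_\tau=2g-1.
\end{equation}
We fix it.

\subsection{Regluing}

Let $g\le h\le2g$, and put $h'=h-\lceil\Delta\rceil$ and $t=h'/g\in[1/2,2]$.
Take $N'_\tau=\lfloor tN_\tau\rfloor$ numbered tiles of each type $\tau$. In
class $\xi$, let $E'_\xi$ be the smaller of the numbers of $+$ and $-$ sides,
and set aside in advance the sides in excess, which we call \textbf{spare}. Both
the number of spare sides and $\sum_\xi|tE_\xi-E'_\xi|$ are at most $D\sqrt g$.
A \textbf{regluing} is one of the $\prod E'_\xi!$ ways to glue the other $+$
and $-$ sides within classes.

Define $\Phi'$ as $\Phi$, with $N'$ and $E'$. We have
$|\log(w_\tau\pi_\tau)|=O(\log g)$, so Stirling's formula gives
\begin{align*}
\Phi'&=t\Phi+t(2g-1)\log t+O(\sqrt g\log g),\\
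\log(2h')!&=t\log(2g)!+2tg\log t+O(\log g).
\end{align*}
Since $\phi$ is bounded, \eqref{eq:profile} yields
\begin{equation}\label{eq:scaled}
\Phi'\ge\log(2h)!+h\phi(g)-O(\Delta\log g).
\end{equation}

Let $f$ be the number of faces of the graph of links of a regluing, with its
cyclic orders. Equivalently, $f$ counts the holes and the interior vertices of
the patch before zipping.

\begin{lem}\label{lem:faces}
For a uniform regluing, $\E f=O(g^{7/8})$.
\end{lem}

\begin{proof}
Put $\Lambda=g^{1/8}$. Call a tile special if it has a spare side, or a side in
a class with $E'_\xi\le\Lambda^3$. There are $O(g^{7/8})$ special tiles, and
they meet $O(g^{7/8})$ faces. There are $O(g/\Lambda)$ faces of length more
than $\Lambda$.

For the other faces, start from a given side and follow its face, revealing
links as they are needed. Stop after $\Lambda$ steps or at a special tile. Each
newly revealed partner is uniform among at least $\Lambda^3-\Lambda$ sides, of
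which $O(\Lambda)$ lie on tiles already visited. So with probability
$1-O(1/\Lambda)$ the revealed links form a tree. A face that closes up using
only the edges of a tree goes round a whole component, which is that tree. By
$(*)$, a component without spare sides is not a tree. Hence the expected number
of these other faces is $O(g/\Lambda)$.
\end{proof}

Thus at least half of the regluings have $f\le Cg^{7/8}$. We call them
\textbf{good}. A good regluing has at most $f$ components. By Euler's formula
its total genus is
\[
\gamma=\tfrac12\Bigl(\sum E'_\xi-\sum N'_\tau\Bigr)+O(f)=h'+O(g^{7/8}),
\]
so $0\le h-\gamma=O(\Delta)$.

Now zip it. A hole with only up and down sides has equally many of each, and
disappears. On the other holes, between two consecutive idle or spare sides,
there remains a run of down sides followed by a run of up sides. Each run has
length at most $L$. So the zipped patch has $O(\Delta)$ free sides. It also has
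$O(\Delta)$ vertices that are not regular. Indeed, such a vertex lies on a hole,
or was interior before zipping, or is the last vertex of a hole that
disappeared.

Cap the zipped patch. Take the connected sum of its components and of a map of
genus $h-\gamma$ with $O(\Delta)$ tiles. This produces a map $M'\in\M_h$ with
\begin{equation}\label{eq:weight}
w(M')\ge e^{-O(\Delta)}\prod_\tau w_\tau^{N'_\tau}.
\end{equation}

\begin{lem}\label{lem:mult}
The number of good regluings that produce a given $M'$ is at most
$g^{O(\Delta)}\prod_\tau N'_\tau!\,\pi_\tau^{-N'_\tau}$.
\end{lem}

\begin{proof}
The zipped patch, without its types, is obtained from $M'$ by removing and
adding $O(\Delta)$ tiles. So it takes at most $g^{O(\Delta)}$ values. Fix one.
Each assignment of types to its tiles comes from at most $\prod N'_\tau!$
regluings. It is therefore enough to show that the sum of $\prod\pi_\tau$ over
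the possible assignments is at most $g^{O(\Delta)}$.

First specify the non-regular vertices, one corner at each of them with its
address, and the marks and classes of the free sides. There are $g^{O(\Delta)}$
choices. Heights change by at most $1$ along an edge, and every regular vertex
has a lower neighbour. So the height of $v$ is the minimum, over non-regular
$u$, of $d(u,v)$ plus the height of $u$. All heights are thus determined.

Next choose the parent edge of each regular vertex $v$. The $d^-(v)$ choices
are compensated by the factor $1/d^-(v)$ in $\prod\pi_\tau$. This determines all
addresses, and it determines the links.

Now remove leaves repeatedly from the graph of links, never removing a tile
that has a spare core side or a spare outgoing pendant side. By $(*)$ and
induction, each removed link is the outgoing pendant link of the removed tile.
The tail of any pendant link that survives is the head of another one. By
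$(*)$, the surviving pendant links therefore form directed cycles, which are
whole components of what remains. So there are at most $3^f$ choices for the
pendant links and their orientations.

Finally, the choices of first sides and of orientations of core links are
compensated by their factors in $\prod\pi_\tau$. All unused factors are at most
$1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
There are at least $\frac12\prod E'_\xi!$ good regluings. By \eqref{eq:weight}
and Lemma \ref{lem:mult}, $\log F_h\ge\Phi'-O(\Delta\log g)$. With
\eqref{eq:scaled}, this gives $\phi(h)\ge\phi(g)-g^{-\beta/2}$ for large $g$ and
$g\le h\le2g$. Apply this along $g,2g,4g,\dots$ and sum the geometric series of
errors. Small values of $g$ are covered because $\phi$ is bounded. We obtain the
theorem with $\kappa=\beta/2$.
\end{proof}

\section{Upper Bound}\label{sec:upper}

\subsection{Large sets}

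\begin{lem}\label{lem:split}
There is $c_1>0$ such that, for $0\le k\le h$ and $m\ge0$,
\[
F_k(m)F_{h-k}(m)\le C\exp(Ch^{1-\kappa}-c_1m)F_h.
\]
\end{lem}

\begin{proof}
We may assume $k\le h/2$. By Theorem \ref{thm:mono},
\[
F_kF_{h-k}\le Ce^{Ch^{1-\kappa}}\binom{2h}{2k}^{-1}F_h
\le Ce^{Ch^{1-\kappa}}4^{-k}F_h.
\]
By \eqref{eq:tail}, $F_k(m)/F_k\le(C^{k+1}e^{-\eta m})^\theta$ for any
$\theta\in(0,1)$, since the left side is at most $1$. Choose $\theta$ with
$C^\theta\le4$.
\end{proof}

Put $\psi_n(x)=x\log(eDn/x)$. On $(0,Dn]$ this function is increasing and at
least $x$.

\begin{lem}\label{lem:large}
On the event $2m\le|M_h|\le n$, the expected number of sets $S$ of $m\ge1$ tiles
of $M_h$ with $p$ components and $|\partial S|=\ell$ is at most
\[
\exp\bigl(-cm+C\ell+C\psi_n(p)+Cn^{1-\kappa}\bigr).
\]
\end{lem}

\begin{proof}
We may assume $p\le\ell\le Dn$ and $h\le Dn$. Order the components and root each
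of them. Let the $i$th have $m_i$ tiles, $\ell_i$ free sides and genus $k_i$,
and put $k=\sum k_i$. Replace each component by its connector. We get a map of
genus $h-k$ with between $m$ and $Cn$ tiles, which we root at the first
connector. To go back we need the components, the roots of the other $p-1$
connectors, and the original root. By Lemma \ref{lem:surg}(iv), the expectation
is at most
\[
\frac{(Cn)^p}{p!\,F_h}\,C_\ve^\ell e^{\ve m}
\sum_{(m_i),(\ell_i),(k_i)}F_{h-k}(m)\prod_iF_{k_i}(m_i).
\]
There are at most $2^\ell$ sequences $(\ell_i)$ and at most
$\binom mp\le e^{\ve m}\ve^{-p}$ sequences $(m_i)$. By Lemma \ref{lem:surg}(i),
the bound is at most
\[
\frac{(Cn)^p}{p!}\,C_\ve^\ell e^{2\ve m}
\sum_{k=0}^h\frac{F_k(m-p)F_{h-k}(m-p)}{F_h}.
\]
Apply Lemma \ref{lem:split} and take $\ve=c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp} part (ii)]
Take $h=g$ and $n=C_0g$, and sum over $m,\ell,p$. With high probability every
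$S$ with $|S|\le|M_g|/2$ and $p$ components satisfies
$|S|\le C(|\partial S|+\psi_n(p)+g^{1-\kappa})$. Use $p=1$ for connected sets
and $p\le|\partial S|$ in general.
\end{proof}

We now apply Lemma \ref{lem:large} inside subsets of $M_g$. The error term then
involves the size of the subset in place of $g$.

\begin{prop}\label{prop:nested}
There is $K$ such that, with probability at least $1-\exp(-g^c)$, the following
holds. Let $\emptyset\ne A'\subsetneq A$ be proper connected sets of tiles of
$M_g$ with $n=|A|\ge g^{1/3}$ and $\partial A\cap\partial A'=\emptyset$. Put
$\ell=|\partial A|$ and $\ell'=|\partial A'|$, and let $S=A\setminus A'$ have
$p$ components.
\begin{itemize}
\item[(a)] If $|S|\le n/2$, then $|S|\le K(\ell+\ell'+\psi_n(p)+n^{1-\kappa})$.
\item[(b)] If $|A'|\le n/2$, then $|A'|\le K(\ell'+\psi_n(\ell)+n^{1-\kappa})$.
\end{itemize}
\end{prop}

\begin{proof}
Fix values of $n,\ell,\ell',p,|S|$ that violate (a) or (b), and fix the genus
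$h$ of $A$. Let $\mathcal A$ be the family of rooted patches $A$ that have a
subset $A'$ with these parameters, and let $w(\mathcal A)$ be its total weight.
By Lemma \ref{lem:surg}(iii) and (i), $M_g$ contains a member of $\mathcal A$ at
the root with probability at most
\[
C^\ell w(\mathcal A)F_{g-h}/F_g\le C^\ell w(\mathcal A)/F_h.
\]
Capping $A$ gives a map $\hat A\in\M_h$ with between $n$ and $Cn$ tiles. The
patch $A$ is recovered from $\hat A$ and the $\ell$ sides that were free.

In case (a), $S$ has boundary $\ell+\ell'$ in $\hat A$, and the $\ell$ sides lie
on this boundary. Given $(\hat A,S)$ there are at most $2^{\ell+\ell'}$ choices
for them, and we apply Lemma \ref{lem:large} to $S$. In case (b), there are at
most $e^{C\psi_n(\ell)}$ choices for the $\ell$ sides, and we apply the lemma to
the connected set $A'$. In both cases, for $K$ large, the probability is at most
$\exp(-n^{1-\kappa})$. Rerooting and summing over the parameters cost only a
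power of $g$.
\end{proof}

\subsection{From isoperimetry to the diameter}

Fix $q$. By Lemma \ref{lem:small} and rerooting we may increase $K$ so that,
with probability $1-O(g^{-q})$, we have $|M_g|\le C_0g$, properties (a) and (b)
hold, and
\begin{itemize}
\item[(c)] every connected $S$ with $K\log g\le|S|\le2g^{1/3}$ satisfies
$|\partial S|\ge\delta|S|$.
\end{itemize}
The rest of the argument is deterministic. Distances and balls are taken in the
dual graph, and constants may depend on $K$. Say that a pair $(R,W)$, with
$W\le C_0g$, \textbf{occurs} if there are tiles $x,y$ at distance $R$ with
$|B_R(x)|\le W$.

\begin{lem}\label{lem:descent}
There is $C_1$ such that, if $(R,W)$ occurs and $R\ge C_1\log g$, then
$W\ge g^{1/3}$ and $(R',W^{1-\kappa/2})$ occurs for some $R'\ge R/C_1$.
\end{lem}

\begin{proof}
\emph{Hulls.} For $0\le r<R$, let $H_r$ be the union of $B_r(x)$ and the
components of its complement that contain no tile at distance $R$ from $x$.
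These sets are connected, increasing, and contained in $B_{R-1}(x)$. Put
$m_r=|H_r|$ and $\ell_r=|\partial H_r|\ge1$. The edges of $\partial H_r$ join
distance $r$ to distance $r+1$, so
\begin{equation}\label{eq:grow}
m_{r+1}-m_r\ge\ell_r/D.
\end{equation}
Let $r<r'$. Each component of $H_{r'}\setminus H_r$ meets $\partial H_r$,
because $H_{r'}$ is connected. It also meets $\partial H_{r'}$, because it is
joined to distance $R$ outside $H_r$. So there are at most
$\min(\ell_r,\ell_{r'})$ components.

By (c) and \eqref{eq:grow}, only $O(\log g)$ radii have $m_r\le2g^{1/3}$. Every
other radius lies in one of the intervals
\[
\mathcal I_j=\{r:2^j\le m_r<2^{j+1}\},\qquad g^{1/3}\le2^j\le W.
\]
We consider only those $j$ for which $\mathcal I_j$ is nonempty. Let $r_j$
minimise $\ell_r$ on $\mathcal I_j$, and put
\[
\lambda_j=\ell_{r_j},\qquad d_j=\log\frac{eD2^{j+1}}{\lambda_j},\qquad
u_j=2K\bigl(\lambda_jd_j+2\cdot2^{j(1-\kappa)}\bigr).
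\]
Then $1\le d_j\le Cj$, and consequently $u_j\le C2^je^{-cd_j}$. Call $j$
\textbf{deep} if $\lambda_j<2^{j(1-\kappa)}$.

\emph{The sum of the $d_j$.} Let $j_1<j_2<\cdots$ be the indices with
$\lambda_j\le2^j/(2K)$. All other indices have $d_j\le C$. For $k\ge3$, put
$i=j_{k-2}$ and $j=j_k$. Then $m_{r_i}\le m_{r_j}/2$, so (b) applies to
$H_{r_i}\subset H_{r_j}$ and gives
\[
2^i\le K\lambda_i+u_j/2\le2^{i-1}+u_j/2.
\]
Hence $2^i\le C2^je^{-cd_j}$, that is, $d_{j_k}\le C(j_k-j_{k-2})$. Summing,
\begin{equation}\label{eq:depth}
\sum_jd_j\le C\log g.
\end{equation}
A deep index has $d_j\ge c\log g$. So there are boundedly many deep indices.

\emph{The length of $\mathcal I_j$.} For $r\in\mathcal I_j$, put
$z_r=|m_r-m_{r_j}|$. The hulls $H_r$ and $H_{r_j}$ have sizes within a factor
$2$, and their difference has at most $\lambda_j$ components. So (a) gives
\[
z_r\le2K\ell_r+u_j/2.
\]
If $z_r>u_j$, then $m_{r+1}-m_r\ge z_r/(4KD)$ by \eqref{eq:grow}. Along such
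radii, $z_r$ decreases geometrically before $r_j$ and increases geometrically
after $r_j$. It stays between $\lambda_j$ and $2^j$, so there are at most $Cd_j$
such radii. The remaining radii form an interval
$\mathcal J_j=[r_-,r_+]$ with
\[
m_{r_+}-m_{r_-}\le2u_j,\qquad r_+-r_-\le2Du_j/\lambda_j.
\]
If $j$ is not deep, the last bound is at most $Cd_j$. By \eqref{eq:depth},
\[
R\le C\log g+\sum_{j\text{ deep}}|\mathcal J_j|.
\]

\emph{Conclusion.} If $R\ge C_1\log g$ with $C_1$ large, some deep $j$ has
$r_+-r_-\ge R/C$. In particular $W\ge2^j\ge g^{1/3}$. Let $x'$ be the tile at
distance $\lfloor(r_-+r_+)/2\rfloor$ from $x$ on a geodesic to $y$, and put
$R'=\lfloor(r_+-r_-)/3\rfloor$. The ball $B_{R'}(x')$ lies in $B_{r_+}(x)$. It
avoids $B_{r_-}(x)$ and is joined to $y$ outside $B_{r_-}(x)$. So it lies in
$H_{r_+}\setminus H_{r_-}$, and its size is at most
\[
2u_j\le Cj2^{j(1-\kappa)}\le W^{1-\kappa/2}.
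\]
The geodesic contains a tile at distance $R'$ from $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist} part (ii)]
Let $R$ be the diameter of the dual graph, so that $(R,C_0g)$ occurs. Choose $k$
with $(1-\kappa/2)^k<1/4$. If $R\ge C_1^{k+1}\log g$, then $k$ applications of
Lemma \ref{lem:descent} give a pair $(R',W)$ that occurs with $R'\ge C_1\log g$
and $W<g^{1/3}$. This contradicts the same lemma. Finally,
$\diam(M_g)\le D(R+1)$.
\end{proof}

\subsection{Remaining proofs}\label{sec:rem}

\begin{proof}[Proof of Lemma \ref{lem:neck}]
By Proposition \ref{prop:crude} and \eqref{eq:tail}, the terms with
$\min(k,g-k)<g^{1/3}$ add up to at most $CF_g/g$.

A \textbf{neck} is a subpatch equal to the connector of the words of two tiles.
To \textbf{open} it is to replace it by these two tiles. Call a neck essential
if opening it gives either a connected map, or two maps of genus at least
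$g^{1/3}$. By the constructions in Lemma \ref{lem:surg}(i) and (ii), the rest of
the left side is at most
\[
CF_g\,\P(\text{the root lies in an essential neck}).
\]
Necks have bounded size, and $M_g$ has at least $g$ sides. So it suffices to
show that, with probability $1-O(1/g)$, every family of essential necks with
disjoint tiles has $O(g^{2/3}\log g)$ members.

We first open many necks at once, in the spirit of \cite{Li1}. Suppose
$|M_g|\le C_0g$ and some $j$ disjoint necks can be opened without disconnecting
the map. Ordering and opening them gives a map of genus $g-j$ with $2j$ marked
tiles. Since $F_jF_{g-j}\le CF_g$, this has probability at most
\[
\frac{(Cg^2)^jF_{g-j}}{j!\,F_g}\le\frac{(Cg^2)^j}{j!\,(2j)!}
\le\Bigl(\frac{Cg^2}{j^3}\Bigr)^j.
\]
This is at most $e^{-j}$ if $j$ is a large multiple of $g^{2/3}$. So we may
assume that no such $j$ necks exist. By Theorem \ref{thm:dist}(ii), we may also
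assume that the dual diameter is $O(\log g)$.

Open all the necks of a disjoint essential family. Let $G$ be the connected graph
whose vertices are the resulting components and whose edges are the necks. Its
cycle rank is less than $j$, and it has a rooted spanning tree of height
$O(\log g)$. Every edge that is not a bridge lies on a fundamental circuit, so
there are $O(j\log g)$ such edges. The bridges that have no other bridge among
their descendants cut off disjoint parts of genus at least $g^{1/3}$, so they
number at most $g^{2/3}$. Every other bridge is an ancestor of one of them.
Thus $G$ has $O(g^{2/3}\log g)$ edges.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:crude}}\label{app}

\paragraph{Lower bound.} Fix a letter $a$. For $g=0$, glue together the two free
sides of the connector of $a\bar a$. For $g\ge1$, the connector of
$(a\bar a)^{4g}$ is a disc with $O(g)$ tiles. View it as a $4g$-gon whose sides
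are the blocks $a\bar a$, any two of which can be glued. The number of pairings
of the sides of a $4g$-gon that give genus $g$ is $(4g)!/(4^g(2g+1)!)$, see
\cite{HZ}. They give distinct rooted maps, each of weight at least $c^g$. This
proves the lower bound and the last assertion.

\paragraph{Upper bound.} We use two results on graphs with $n$ vertices and
bounded degree. A graph of genus at most $g$ becomes planar after the removal of
$O(\sqrt{gn})$ edges \cite{DV}. For every $\ve>0$, a planar graph splits into
components of size at most $C_\ve$ after the removal of $\ve n/2$ edges
\cite{LT}.

Let $M\in\M_g$ have $n$ tiles. Apply both results to its dual graph, and unglue
the corresponding edges. At most $g$ of the resulting patches have positive
genus. Unglue all their edges, and also the root edge. We have now cut $M$ into
connected patches of genus $0$ by ungluing $\ell$ edges, where
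\[
1\le\ell\le\ve n+C_\ve(g+1).
\]

Root each patch at a free side, and choose a dual spanning tree in it by a rule
that depends only on the rooted patch. In the dual of $M$, contract these trees
and delete the other edges that are still glued. The result is a rooted map with
$\ell$ edges and genus at most $g$. The map $M$ is determined by this coarse
map, a distinguished half-edge at each of its vertices, and the rooted patches.
By \eqref{eq:count}, there are at most $C^\ell(2g)!$ choices for the first two.

A vertex of degree $j$ carries a patch $A$ of genus $0$ with $j$ free sides. By
(S) and Lemma \ref{lem:surg}(iv), applied with $\eta_0/4$, the sum of
$w(A)e^{\eta_0|A|/2}$ over all such rooted patches is at most $C^j$. The degrees
add up to $2\ell$, so
\[
e^{\eta_0n/2}\sum_{M\in\M_g,\ |M|=n}w(M)
\le(2g)!\sum_{\ell\le\ve n+C_\ve(g+1)}C^\ell,
\]
where $C$ does not depend on $\ve$. Choose $\ve$ with $C^\ve\le e^{\eta_0/4}$,
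and sum over $n\ge m$. This gives the upper bound with $\eta=\eta_0/4$.
\hfill$\square$

\end{document}
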